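\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{main}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\pd}{pd}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\p}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title{The dimension of the partial Torelli groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a subspace of the first homology of a closed oriented surface of genus $g\geq 2$, and suppose that the intersection form has rank $2k$ on $V$. We prove that the group of mapping classes fixing $V$ pointwise has virtual cohomological dimension $4g-5-k$. For symplectic $V$, this was conjectured by Bestvina, Bux, and Margalit. We also prove that the rational homology of this group in degree $4g-5-k$ is infinite dimensional whenever $V\neq 0$. The main tool is a new filtration of the complex of cycles, in which the cells with oversized stabilizers are absorbed by their faces.
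\end{abstract}

\maketitle

\section{Introduction}

Let $S=S_g$ be a closed, connected, oriented surface of genus $g$, with mapping class group $\Mod(S)$. For a subspace $V$ of $H_1(S,\Q)$, the \emph{partial Torelli group} is
\[ \I(V)=\{f\in\Mod(S) : f_*(v)=v \text{ for all } v\in V\}. \]
Thus $\I(0)=\Mod(S)$, while $V=H_1(S,\Q)$ gives the Torelli group. The pointwise stabilizer of any subgroup of $H_1(S,\Z)$ is of this form. The \emph{genus} of $V$ is half the rank of the restriction to $V$ of the intersection form. This restriction is allowed to be degenerate.

\p{Cohomological dimension.} We write $\cd$ and $\vcd$ for cohomological dimension and virtual cohomological dimension. Harer showed that $\vcd(\Mod(S_g))=4g-5$ \cite{harer}, and Bestvina--Bux--Margalit showed that the Torelli group has cohomological dimension $3g-5$ \cite{bbm}. Our first theorem gives the dimension of every partial Torelli group.

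\begin{main}\label{main:dim}
Let $g\geq 2$. If $V\subseteq H_1(S_g,\Q)$ is any subspace of genus $k$, then
\[ \vcd(\I(V))=4g-5-k. \]
\end{main}

For symplectic $V$, this is Conjecture 1.2 in the 2007 preprint version of \cite{bbm}. The lower bound is indicated there, and comes from a construction of Mess \cite{mess}. The new part is the upper bound. To our knowledge, the best upper bound previously available for $0<k<g$ was Harer's $4g-5$.

\p{Infinite generation of top homology.} The top homology of the Torelli group is infinitely generated \cite{bbm}. We show that this happens as soon as a single nonzero homology class is fixed.

\begin{main}\label{main:top}
Let $g\geq 2$, and let $V\subseteq H_1(S_g,\Q)$ be a nonzero subspace of genus $k$. Then $H_{4g-5-k}(\I(V),\Q)$ is infinite dimensional. The same holds for every finite index subgroup of $\I(V)$.
\end{main}

In particular, none of these groups has an Eilenberg--MacLane space with finite $(4g-5-k)$-skeleton. The hypothesis $V\neq 0$ is necessary, since $H_{4g-5}(\Mod(S_g),\Q)=0$; see \cite{cfp}.

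\p{Strategy.} A nonzero integral class $x\in V$ determines a contractible complex $\B$, the complex of cycles of \cite{bbm}, on which $\I(V)$ acts. The dimension of the Torelli group was computed by bounding, for each cell, the sum of its dimension and the dimension of its stabilizer. Bestvina--Bux--Margalit pointed out that this cannot prove their conjecture: for $g=3$ and $k=1$ the desired bound is $6$, but there is a $2$-cell whose stabilizer contains $\Z^5$.

We find that all of the excess is caused by one kind of subsurface. A cell of $\B$ is given by an oriented multicurve, and we call a complementary region a \emph{funnel} if it has genus zero and exactly one outgoing boundary component. Each cell has a canonical face with no funnels, its \emph{core}. In Section~\ref{sec:funnels} we filter $\B$ so that all cells with the same core are attached at once. The order of attachment is given by a weighted count of lattice points.

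The cells with core $M$ form a chain complex $C(M)$. In Section~\ref{sec:birman} we show that the dimension estimates coming from the Birman exact sequence remain valid when the trivial module is replaced by $C(M)$. So only the cells without funnels need to be counted, and in Section~\ref{sec:stab} we see that they give the bound $4g-5-k$. The argument is an induction on $g$, with Harer's theorem supplying the case $V=0$.

Section~\ref{sec:mess} gives the lower bound. In Section~\ref{sec:top} we prove Theorem~\ref{main:top} by showing that fundamental classes of Mess subgroups first appear at arbitrarily late stages of the filtration.

\p{History.} The name ``partial Torelli group'' is taken from Putman, who proved homological stability for such groups \cite{putman}. For the Torelli group itself, Gaifullin proved that the homology is infinitely generated in degrees $2g-3$ through $3g-6$ \cite{gai1} and finitely generated in degrees at most $g-2$ \cite{gai2}. The cells and abelian subgroups in Section~\ref{sec:top} are similar to ones used in \cite{gai1}. Below the Torelli group, the Johnson kernel has dimension $2g-3$ \cite{bbm}, and Minahan proved the same for all later terms of the Johnson filtration \cite{minahan}.

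Hatcher--Margalit used the total weight of a cycle as a Morse function on $\B$, lowering it by merging two curves across a pair of pants \cite{hm}. Such a pair of pants is the simplest funnel. Their method was developed by Minahan and by Gaifullin in order to study the connectivity of the complex of homologous curves; see \cite{gai3}. Our height function is built from the same total weight. We also use the trees found by Kent--Leininger--Schleimer in the curve complex of a punctured surface \cite{kls}.

\section{The complex of cycles}\label{sec:complex}

We recall the complex of \cite{bbm}, in the formulation of \cite[Section 2]{hm}, where the facts about its cells stated below are proved. Throughout, $g\geq 2$ and $x\in H_1(S,\Z)$ is nonzero.

\p{Multicurves.} A \emph{multicurve} is a finite set of disjoint, homotopically nontrivial, pairwise nonisotopic simple closed curves, considered up to isotopy. Let $M$ be a nonempty oriented multicurve. Its \emph{regions} are the components of the surface obtained by cutting $S$ along $M$. No region is a disk or an annulus.

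A boundary component of a region $R$ is \emph{outgoing} if its orientation agrees with the boundary orientation, and \emph{incoming} otherwise. The \emph{dual graph} has a vertex for each region. It has an edge for each curve, directed from the region where the curve is outgoing to the region where it is incoming. Let $\partial R\in\Z^M$ be the sum of the outgoing curves of $R$ minus the sum of the incoming curves. These elements span the kernel of $\R^M\to H_1(S,\R)$, and the only relation among them is $\sum\partial R=0$.

Let $N$ be the number of regions, let $Z$ be the number of regions of genus zero, and let $D$ be the dimension of the span of $M$ in homology. If the region $R$ has genus $g_R$ and $p_R$ boundary components, then
\begin{equation}\label{eq:count}
|M|=D+N-1,\qquad \sum g_R=g-D,\qquad \sum p_R=2|M|.
\end{equation}

\p{The construction.} We say that $M$ is \emph{reduced} if no nonzero element of $\R^M_{\geq 0}$ is null-homologous. Equivalently, every edge of the dual graph lies on a directed cycle. In this case every region has both incoming and outgoing boundary. Set
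\[ P_M=\{w\in\R^M_{\geq 0} : [w]=x\}. \]
We call $M$ a \emph{cell} if it is reduced and some point of $P_M$ has all coordinates positive. Then $P_M$ is a compact polytope of dimension $N-1$ with integral vertices. Its faces are the $P_{M'}$ for cells $M'\subseteq M$. Gluing the polytopes along common faces gives the \emph{complex of cycles} $\B=\B_x(S)$, on which the stabilizer of $x$ in $\Mod(S)$ acts.

\begin{theorem}[Bestvina--Bux--Margalit]\label{thm:contractible}
The complex $\B$ is contractible.
\end{theorem}

\section{A filtration of the complex of cycles}\label{sec:funnels}

The goal of this section is to sort the cells of $\B$ into families, and to show that the families can be attached one after another (Proposition~\ref{prop:filtration}).

\subsection{Funnels and cores}

A region of a cell is a \emph{funnel} if it has genus zero and exactly one outgoing boundary component. The corresponding curve is the \emph{outlet} of the funnel. The cells without funnels satisfy the following inequality.

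\begin{lemma}\label{lem:count}
If $M$ is a funnel-free cell, then $Z\leq D-1$.
\end{lemma}

\begin{proof}
Counting outgoing boundary components gives $|M|\geq N+Z$. Now apply \eqref{eq:count}.
\end{proof}

\begin{lemma}\label{lem:forest}
In the dual graph of any cell, the outlets form a forest.
\end{lemma}

\begin{proof}
Suppose that some embedded cycle consists of outlets. Distinct outlets start at distinct vertices, so the cycle is directed and all of its vertices are funnels. No other edge starts on the cycle. Since the graph is connected and each edge lies on a directed cycle, the cycle is the whole graph. But then every region is an annulus, which is impossible.
\end{proof}

The \emph{core} of a cell is the multicurve obtained by deleting all outlets. We now describe the cells with a given core.

Let $R$ be a region that is not a funnel. A curve $c$ in $R$ is \emph{admissible} if it cuts off a genus zero subsurface $\Delta_c$ whose other boundary components are $n_c\geq 2$ incoming boundary components of $R$. We orient $c$ to be outgoing for $\Delta_c$. The other side of $c$ contains all of the genus and all of the outgoing boundary of $R$, so $c$ is essential and not boundary parallel. An \emph{admissible system} is a possibly empty set of disjoint, pairwise nonisotopic admissible curves. The subsurfaces $\Delta_c$ of such a system are pairwise nested or disjoint.

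If $M$ has no funnels and $\sigma$ is a union of admissible systems in its regions, define a linear map
\[ \rho:\R^{M\cup\sigma}\to\R^M \]
by fixing each curve of $M$ and sending $c\in\sigma$ to the sum of the $n_c$ incoming curves of $\Delta_c$. This map preserves homology classes, integrality, and nonnegativity. Writing $\|w\|$ for the sum of the coordinates of $w$, we have
\begin{equation}\label{eq:weight}
\|\rho(w)\|=\|w\|+\sum_{c\in\sigma}(n_c-1)w_c .
\end{equation}

\begin{lemma}\label{lem:core}
The core of a cell is a funnel-free cell. If $M$ is a funnel-free cell, then the cells with core $M$ are exactly the multicurves $M\cup\sigma$, where $\sigma$ is a union of admissible systems in the regions of $M$.
\end{lemma}

\begin{proof}
Consider a cell with set of outlets $\sigma$ and core $M$. By Lemma~\ref{lem:forest}, each region of $M$ is a union of some number $m$ of regions of $M\cup\sigma$, glued in the pattern of a tree along $m-1$ outlets. Exactly $m-1$ of these pieces are funnels. The union has the same genus and the same outgoing boundary as the remaining piece, and so it is not a funnel. Each $c\in\sigma$ cuts off the union of the funnels that precede it in the tree, so $c$ is admissible. Finally, $M$ is reduced because $M\cup\sigma$ is, and $\rho$ takes a positive point of $P_{M\cup\sigma}$ to a positive point of $P_M$.

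Conversely, let $M$ and $\sigma$ be as in the second statement. By \eqref{eq:weight}, $\rho$ takes nonzero nonnegative vectors to nonzero vectors, so $M\cup\sigma$ is reduced. If $w\in P_M$ is positive, then $w+\epsilon\sum_{c\in\sigma}(c-\rho(c))$ is a positive point of $P_{M\cup\sigma}$ for small $\epsilon>0$. Thus $M\cup\sigma$ is a cell. For $c\in\sigma$, the region of $M\cup\sigma$ that lies in $\Delta_c$ and is adjacent to $c$ is a funnel with outlet $c$. Every other region has the genus and the outgoing boundary of a region of $M$. So the core is $M$.
\end{proof}

\subsection{The height function}

Define the \emph{height} of a funnel-free cell $M$ by
\[ h(M)=\sum_{w\in P_M\cap\Z^M}\|w\| . \]
This is a positive integer, and it is invariant under the stabilizer of $x$.

\begin{lemma}\label{lem:height}
Let $M\cup\sigma$ be a cell with core $M$. If $M'\subseteq M\cup\sigma$ is a funnel-free cell other than $M$, then $h(M')<h(M)$.
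\end{lemma}

\begin{proof}
First, every region of $M'$ contains a region of $M\cup\sigma$ that is not a funnel. Indeed, suppose that it were a union of $m$ funnels. The curves along which these are glued are outlets, so they form a tree with $m-1$ edges by Lemma~\ref{lem:forest}. The union would then have genus zero and one outgoing boundary component, contrary to the assumption on $M'$.

Next, we claim that $\rho:P_{M'}\to P_M$ is injective. The kernel of $\rho$ is spanned by the vectors $c-\rho(c)$ for $c\in\sigma$, and $c-\rho(c)$ is the sum of $\partial R$ over the funnels $R\subseteq\Delta_c$. So if $w,w'\in P_{M'}$ have the same image, then
\[ w-w'=\sum u(R)\,\partial R, \]
where $u$ is a function on the regions of $M\cup\sigma$ that vanishes on those that are not funnels. The coefficient of a curve in this sum is the difference of the values of $u$ on its two sides. Since $w-w'$ is supported on $M'$, the function $u$ is constant on each region of $M'$. By the first paragraph $u=0$, and the claim follows.

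Thus $\rho$ injects the integral points of $P_{M'}$ into those of $P_M$, and \eqref{eq:weight} gives $h(M')\leq h(M)$. Suppose that equality holds. Then the injection is a bijection. Also, every integral point of $P_{M'}$ has zero coordinates on $\sigma$, and so is fixed by $\rho$. The two polytopes therefore have the same integral points. Their vertices are integral, so $P_{M'}=P_M$ and $M'=M$.
\end{proof}

For a region $R$ that is not a funnel, let $C(R)$ be the chain complex generated in degree $q\geq 0$ by the ordered admissible systems $[c_1,\dots,c_q]$, where reordering multiplies a generator by the sign of the permutation, and
\[ \partial[c_1,\dots,c_q]=\sum_i(-1)^{i-1}[c_1,\dots,\widehat{c_i},\dots,c_q]. \]
The empty system gives $C_0(R)=\Z$. For a funnel-free cell $M$, let $C(M)=\bigotimes_R C(R)$, where $R$ runs over the regions of $M$. Let $O_M$ be the infinite cyclic group generated by an orientation of $P_M$, regarded as a chain complex concentrated in degree $\dim P_M$.

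\begin{prop}\label{prop:filtration}
The cells whose cores have height at most $n$ form a subcomplex $\B_n$ of $\B$. We have $\B_0=\emptyset$ and $\bigcup\B_n=\B$. There are isomorphisms of chain complexes
\[ C_*(\B_n,\B_{n-1})\cong\bigoplus_{h(M)=n}O_M\otimes C(M), \]
where $M$ runs over funnel-free cells. These are equivariant under the stabilizer of $x$.
\end{prop}

\begin{proof}
Consider a face of a cell $M\cup\sigma$ with core $M$, and apply Lemma~\ref{lem:height} to the core of this face. Either the face is $M\cup\sigma'$ with $\sigma'\subseteq\sigma$, or its core has height less than $h(M)$. So $\B_n$ is a subcomplex, and the relative chain complex splits according to cores. By Lemma~\ref{lem:core}, the summand for $M$ has one generator for each $\sigma$.

The map $w\mapsto(\rho(w),(w_c)_{c\in\sigma})$ identifies the affine span of $P_{M\cup\sigma}$ with the product of the affine span of $P_M$ and $\R^\sigma$. Hence an orientation of $P_M$ and an ordering of $\sigma$ determine an orientation of $P_{M\cup\sigma}$. The facet obtained by deleting $c\in\sigma$ is given by $w_c=0$, and the cell lies on the side $w_c\geq 0$. So the incidence numbers are those of $O_M\otimes C(M)$ up to one overall sign, which is removed by multiplying the generators by $(-1)^{|\sigma|}$.
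\end{proof}

\section{The Birman exact sequence and projective dimension}\label{sec:birman}

Adding a puncture to a surface that is already punctured raises the dimension of a group of mapping classes by at most one. In this section we prove the same statement for the complexes $C(R)$.

\subsection{Projective dimension}

Let $C$ be a chain complex of $\Z G$-modules in nonnegative degrees. Its \emph{projective dimension} $\pd_G C$ is the least $n$ such that there is a quasi-isomorphism to $C$ from a complex of projective $\Z G$-modules in degrees $0,\dots,n$. Equivalently, it is the least $n$ such that the hyper-Ext groups $\mathrm{Ext}^i_{\Z G}(C,A)$ vanish for all $i>n$ and all modules $A$; see \cite{af}. For example, $\pd_G\Z=\cd(G)$.

\begin{fact}\label{fact:pd}
Projective dimension has the following properties.
\begin{enumerate}
\item It does not increase under restriction to a subgroup or induction from a subgroup. For a direct sum, it is the supremum over the summands.
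\item If $C$ and $C'$ consist of free abelian groups, then
$\pd_{G\times G'}(C\otimes C')\leq\pd_GC+\pd_{G'}C'$.
\item If $C$ is the union of subcomplexes $0=C^0\subseteq C^1\subseteq\cdots$ with $\pd_G(C^n/C^{n-1})\leq d$ for all $n$, then $\pd_GC\leq d$.
\item Let $1\to K\to G\to Q\to 1$ be exact. If $C$ is a complex of $\Z Q$-modules and $E$ is a $\Z G$-module that is free over $\Z$, then
$\pd_G(C\otimes E)\leq\pd_QC+\pd_KE$.
\end{enumerate}
\end{fact}

\begin{proof}
For (1) and (2), apply the operation in question to the projective complexes. For (3), the long exact sequences show that $\mathrm{Ext}^i(C^n,A)=0$ for $i>d$ and that the maps $\mathrm{Ext}^d(C^n,A)\to\mathrm{Ext}^d(C^{n-1},A)$ are surjective. So in the Milnor sequence for $\mathrm{Ext}^i(C,A)$ with $i>d$, both the $\lim$ and the $\lim^1$ terms vanish. For (4), we may assume that $C$ is a projective complex of length $\pd_QC$. Each $C_i\otimes E$ is then a summand of a sum of copies of $\Z Q\otimes E\cong\mathrm{Ind}_K^GE$. Apply (1), and then apply (3) to the filtration by degree.
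\end{proof}

\subsection{Trees}

Let $F$ be a closed or punctured surface with $\chi(F)<0$, and let $z\in F$. Write $\pi=\pi_1(F,z)$, and write $\PMod$ for the group of mapping classes that fix each puncture. The Birman exact sequence \cite[Section 4.2]{fm} is
\[ 1\to\pi\to\PMod(F-z)\to\PMod(F)\to 1. \]

Let $\tau$ be a multicurve in $F$, where we allow curves that bound once-punctured disks. A \emph{placement} of $\tau$ is an isotopy class of $1$-manifolds in $F-z$ of one of two kinds. A \emph{vertex placement} is isotopic to $\tau$ in $F$. An \emph{edge placement} is isotopic in $F$ to $\tau$ with one curve replaced by two parallel copies, and has $z$ in the annulus between the copies. Deleting either copy gives a vertex placement, so the placements form a graph $\T(\tau)$.

When no curve bounds a punctured disk, the next lemma is \cite[Theorem 7.1]{kls}. We include a proof that covers the general case.

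\begin{lemma}\label{lem:tree}
The graph $\T(\tau)$ is $\pi$-equivariantly isomorphic to the tree dual to the preimage $\tilde\tau$ of $\tau$ in the universal cover of $F$.
\end{lemma}

\begin{proof}
Fix a lift $\tilde z$ of $z$, and fix disjoint annular neighborhoods of the curves of $\tau$. Given a placement, choose an ambient isotopy of $F$ that carries it to $\tau$, except that a doubled curve goes to the boundary of the corresponding annulus. Let $f$ be the resulting homeomorphism and $\tilde f$ the lift given by the isotopy. For a vertex placement, $\tilde f(\tilde z)$ lies in a complementary component of $\tilde\tau$. For an edge placement, it lies in a lifted annulus. This determines a vertex or an edge of the dual tree.

Each lift of a curve of the placement is matched with the unique line of $\tilde\tau$ having the same stabilizer in $\pi$. The cell of the tree is determined by the side of each such lift on which $\tilde z$ lies, so it is independent of the choices. The resulting map preserves incidence, and pushing $z$ around a loop changes the image by the corresponding deck transformation. The map is surjective because $\tilde f(\tilde z)$ can be any point.

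Suppose that two placements, with homeomorphisms $f$ and $f'$, give the same cell. Composing $f'$ with an isotopy supported away from the curves, we may assume that $\tilde f(\tilde z)=\tilde f'(\tilde z)$. Then $f^{-1}f'$ fixes $z$, and it is isotopic to the identity by an isotopy that moves $z$ along a null-homotopic loop. It is therefore trivial in $\PMod(F-z)$, and the two placements agree.
\end{proof}

\subsection{Filling an incoming puncture}

We now regard regions as punctured surfaces, with each puncture labelled incoming or outgoing. An admissible curve is then one that bounds a disk containing at least two incoming punctures and no outgoing punctures. The complex $C(R)$ makes sense for any such surface $R$ that has an outgoing puncture and is not a funnel, and $\PMod(R)$ acts on it. If $R$ has at most one incoming puncture, then $C(R)=\Z$.

\begin{prop}\label{prop:birman}
Let $R$ be as above, and let $F$ be obtained from $R$ by filling an incoming puncture $z$. Suppose that $\chi(F)<0$. If $G$ is a subgroup of $\PMod(R)$ with image $Q$ in $\PMod(F)$, then
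\[ \pd_GC(R)\leq\pd_QC(F)+1. \]
\end{prop}

\begin{proof}
By Fact~\ref{fact:pd}(1), we may assume that $G$ is the full preimage of $Q$. The kernel $\pi$ is free. If $z$ is the only incoming puncture, then $C(R)=C(F)=\Z$, and we apply Fact~\ref{fact:pd}(4) with $E=\Z$.

Otherwise, let $\Lambda$ be the nonempty set of admissible curves in $R$ that enclose $z$ and exactly one other puncture, and let
\[ E=\ker(\Z[\Lambda]\to\Z) \]
be the kernel of the augmentation. By Fact~\ref{fact:pd}(4), it suffices to prove two statements.
\begin{enumerate}
\item $C(R)$ is $G$-equivariantly quasi-isomorphic to $C(F)\otimes E$, shifted up one degree.
\item $E$ is a projective $\Z\pi$-module.
\end{enumerate}

\emph{Step 1.} For an admissible system $\tau$ in $F$, let $\hat\tau$ be the union of $\tau$ with a small circle around each incoming puncture of $F$. Consider the vertices of $\T(\hat\tau)$ for which $z$ lies inside a small circle. That circle is then an element of $\Lambda$. Each element of $\Lambda$ occurs for exactly one vertex, because the rest of $\hat\tau$ can be isotoped in $F$ off a punctured disk in exactly one way up to isotopy. So we regard $\Lambda$ as a set of vertices of $\T(\hat\tau)$.

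Take any other vertex, or any edge, of $\T(\hat\tau)$, and discard the curves that bound once-punctured disks in $R$. The result is an admissible system in $R$. It has $|\tau|$ curves in the case of a vertex and $|\tau|+1$ curves in the case of an edge.

Every admissible system in $R$ arises in this way exactly once. To see this, fill in $z$ and consider the complementary component containing it. If that component is an annulus, then two curves have become parallel, and we have an edge over a curve of $\tau$. If it is a once-punctured disk, we have an edge over a small circle. In all other cases the curves remain admissible and distinct, and we have a vertex. Thus, as a graded group,
\[ C(R)=\bigoplus_\tau C_{*-|\tau|}(\T(\hat\tau),\Lambda). \]

Order the system given by a vertex in the same way as $\tau$. For an edge, list first the copy of the doubled curve that encloses $z$, and then the remaining curves in the order of $\tau$. The differential of $C(R)$ is then a sum of two terms. The first deletes a copy of the doubled curve, and is the cellular boundary map of $(\T(\hat\tau),\Lambda)$. The second is the alternating sum, over $c\in\tau$, of the chain maps induced by the collapses $\T(\hat\tau)\to\T(\hat\tau-c)$, with an extra minus sign on edges. So $C(R)$ is the total complex of a double complex with two rows.

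By Lemma~\ref{lem:tree}, each $\T(\hat\tau)$ is a tree. Hence its relative cellular boundary map is surjective, with kernel
\[ H_1(\T(\hat\tau),\Lambda)\cong\tilde H_0(\Lambda)=E. \]
These kernels therefore form a subcomplex whose inclusion in $C(R)$ is a quasi-isomorphism. The collapses restrict to the identity on $\Lambda$, so this subcomplex is $C(F)\otimes E$, shifted up one degree. All of the identifications are natural under $\PMod(R)$.

\emph{Step 2.} Since $F$ has an outgoing puncture, it deformation retracts onto a finite graph $X$ that contains the union $X_0$ of the small circles. In the universal cover, $\tilde X$ is a tree and $\tilde X_0$ is a disjoint union of lines. By Lemma~\ref{lem:tree}, the $\pi$-set of these lines is $\Lambda$. We obtain an exact sequence
\[ 0\to E\to C_1(\tilde X,\tilde X_0)\to C_0(\tilde X,\tilde X_0)\to 0. \]
The last two modules are free over $\Z\pi$, so $E$ is projective.
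\end{proof}

Let $\bar R$ denote the closed surface obtained by filling all punctures of $R$.

\begin{cor}\label{cor:birman}
Let $R$ be a region of a funnel-free cell. If $G$ is a subgroup of $\PMod(R)$ with image $\bar G$ in $\Mod(\bar R)$, then
\[ \pd_GC(R)\leq
\begin{cases}
p_R-3 & \text{if } g_R=0,\\
\cd(\bar G)+p_R-1 & \text{if } g_R=1,\\
\cd(\bar G)+p_R+1 & \text{if } g_R\geq 2.
\end{cases} \]
\end{cor}

\begin{proof}
Fill the punctures one at a time, starting with the incoming ones. Stop when three remain if $g_R=0$, and when one remains if $g_R>0$. Each incoming puncture costs at most one by Proposition~\ref{prop:birman}. Once these are gone, the complex is $\Z$, and each further puncture costs at most one by the Birman exact sequence and Fact~\ref{fact:pd}(4).

If $g_R=0$, at least two of the three remaining punctures are outgoing, so the final complex is $\Z$. The final group is trivial. If $g_R>0$, the final complex is again $\Z$. The final group maps onto $\bar G$, with trivial kernel if $g_R=1$, and with kernel contained in $\pi_1(\bar R)$ if $g_R\geq 2$. In the last case we use $\cd(\pi_1(\bar R))=2$.
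\end{proof}

\section{Stabilizer dimension}\label{sec:stab}

We now prove the upper bound in Theorem~\ref{main:dim}. Let $\Mod(S)[3]$ be the kernel of the action of $\Mod(S)$ on $H_1(S,\Z/3)$. This finite index subgroup is torsion free \cite[Theorem 6.9]{fm}. If one of its elements preserves a multicurve, then it preserves each curve, with its orientation, and each region \cite[Theorem 1.2]{ivanov}.

Let $V\neq 0$ have genus $k$, let $x\in V$ be any nonzero integral class, and set $\Gamma=\I(V)\cap\Mod(S)[3]$. We denote stabilizers by subscripts.

\begin{prop}\label{prop:stab}
Assume the upper bound of Theorem~\ref{main:dim} for all surfaces of genus between $2$ and $g-1$. Then, for each funnel-free cell $M$,
\[ \dim P_M+\pd_{\Gamma_M}C(M)\leq 4g-5-k. \]
\end{prop}

\begin{proof}
Identify $\Z^M$ with the group generated by the Dehn twists $T_c$ for $c\in M$. Cutting along $M$ gives an exact sequence \cite[Proposition 3.20]{fm}
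\begin{equation}\label{eq:cut}
1\to\Gamma\cap\Z^M\to\Gamma_M\to\prod_R\PMod(R).
\end{equation}
The kernel acts trivially on $C(M)$. Let $L\subseteq H_1(S,\Q)$ be the span of $M$, let $W=V\cap L^\perp$, and let $r$ be the codimension of $W$ in $V$. We will see that fixing $V$ saves at least $r$ dimensions in the kernel and at least $k-r$ in the regions.

\emph{The kernel.} Write $\langle\cdot,\cdot\rangle$ for the intersection form. The multitwist $\prod T_c^{m_c}$ fixes $V$ if and only if
\[ \sum_{c\in M} m_c\,\langle[c],\cdot\rangle\otimes[c]=0 \quad\text{in } V^*\otimes H_1(S,\Q). \]
The functionals $\langle[c],\cdot\rangle$ have common kernel $W$ in $V$, so $r$ of them are independent. Each $[c]$ is nonzero, so the corresponding $r$ tensors are independent as well. Hence $\Gamma\cap\Z^M$ has rank at most $|M|-r$.

\emph{The regions.} There is a natural orthogonal decomposition
\[ L^\perp/L\cong\bigoplus_R H_1(\bar R,\Q). \]
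Let $V_R$ be the projection of $W$ to $H_1(\bar R,\Q)$, and let $k_R$ be its genus. The intersection form on $W$ has rank at least $2k-2r$. It is also the sum of the pullbacks of the forms on the $V_R$. Therefore
\[ \sum k_R\geq k-r. \]

Let $G_R$ be the image of $\Gamma_M$ in $\PMod(R)$. The group $\bar G_R$ fixes $V_R$ pointwise. The same decomposition with $\Z/3$ coefficients shows that it lies in $\Mod(\bar R)[3]$. We have $g_R<g$ by \eqref{eq:count}, so if $g_R\geq 2$, then $\cd(\bar G_R)\leq 4g_R-5-k_R$ by hypothesis. If $g_R=1$, then $\bar G_R$ is a torsion free subgroup of $\SL(2,\Z)$, hence free, and it is trivial when $k_R=1$. Thus $\cd(\bar G_R)\leq 1-k_R$ in this case. Corollary~\ref{cor:birman} now gives
\[ \pd_{G_R}C(R)\leq
\begin{cases}
4g_R+p_R-4-k_R & \text{if } g_R>0,\\
p_R-3 & \text{if } g_R=0.
\end{cases} \]

\emph{The total.} The image of $\Gamma_M$ in \eqref{eq:cut} lies in $\prod G_R$. Using Fact~\ref{fact:pd}(1), (2), (4) and then \eqref{eq:count}, we find
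\begin{align*}
\dim P_M+\pd_{\Gamma_M}C(M)
&\leq (N-1)+(|M|-r)+\sum_R(4g_R+p_R-4-k_R)+Z\\
&\leq (N-1)+3|M|+4(g-D)-4N+Z-k\\
&=4g-4-k+Z-D.
\end{align*}
By Lemma~\ref{lem:count}, this is at most $4g-5-k$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{main:dim}]
We induct on $g$, treating all $V$ at once. For $g=2$ the hypothesis of Proposition~\ref{prop:stab} is empty. The case $V=0$ is Harer's theorem \cite{harer}, so assume $V\neq 0$.

By Proposition~\ref{prop:filtration}, $C_*(\B_n,\B_{n-1})$ is a direct sum of complexes induced from the $\Gamma_M$-complexes $O_M\otimes C(M)$. The group $\Gamma_M$ acts trivially on $O_M$. So Proposition~\ref{prop:stab} gives
\begin{equation}\label{eq:layers}
\pd_\Gamma C_*(\B_n,\B_{n-1})\leq 4g-5-k\qquad\text{for all } n\geq 1.
\end{equation}
By Fact~\ref{fact:pd}(3), the same bound holds for $C_*(\B)$. This complex is quasi-isomorphic to $\Z$ by Theorem~\ref{thm:contractible}, and so $\cd(\Gamma)\leq 4g-5-k$.
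\end{proof}

\section{Partial Torelli Mess subgroups}\label{sec:mess}

The lower bound comes from the construction of Mess \cite{mess}, with some of the Dehn twists omitted as suggested in \cite{bbm}. We set it up in the form needed for Theorem~\ref{main:top}. From now on, $d=4g-5-k$.

Let $S_1$ be a torus with an oriented nonseparating curve $a_1$. For $j\geq 2$, form $S_j$ by removing from $S_{j-1}$ an open disk disjoint from $a_1,\dots,a_{j-1}$ and gluing in a one-holed torus. Let $\delta_j$ be the boundary of this torus, and let $a_j$ be an oriented nonseparating curve in it. Set $A_j=\langle T_{a_j}\rangle$ if $j>k$, and $A_j=1$ if $j\leq k$.

Define $G_2=\langle T_{\delta_2}\rangle\times A_1\times A_2<\Mod(S_2)$. For $j\geq 3$, the mapping class group of $S_{j-1}$ minus the disk, relative to its boundary, maps onto $\Mod(S_{j-1})$. The kernel is the fundamental group of the unit tangent bundle $UT(S_{j-1})$; see \cite[Section 4.2.5]{fm}. Let $\tilde G_{j-1}$ be the preimage of $G_{j-1}$. Extending by the identity, we obtain a subgroup $G_j=\tilde G_{j-1}\times A_j$ of $\Mod(S_j)$ and an exact sequence
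\begin{equation}\label{eq:mess}
1\to\pi_1(UT(S_{j-1}))\times A_j\to G_j\to G_{j-1}\to 1.
\end{equation}

\begin{lemma}\label{lem:mess}
We have $H_d(G_g,\Q)\cong\Q$. The group $G_g$ fixes every homology class orthogonal to $[a_{k+1}],\dots,[a_g]$.
\end{lemma}

\begin{proof}
The group $G_2$ and the kernels in \eqref{eq:mess} are fundamental groups of closed, oriented, aspherical manifolds. Their dimensions add up to $1+3(g-2)+(g-k)=d$. The outer action of $G_{j-1}$ on $\pi_1(UT(S_{j-1}))$ is by derivatives of orientation preserving diffeomorphisms, and $A_j$ is central. So $G_{j-1}$ acts trivially on the top homology of the kernel. The first statement follows inductively from the top corner of the Hochschild--Serre spectral sequence.

The subgroups $\pi_1(UT(S_{j-1}))$ act trivially on the homology of $S_j$. By induction, the image of $G_g$ in $\Sp(2g,\Z)$ is generated by the images of the $T_{a_i}$ with $i>k$. This gives the second statement.
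\end{proof}

\begin{lemma}\label{lem:basis}
Let $V\neq 0$ have genus $k$. There is a nonzero integral class $x\in V$ with the following property. For every $n$, we can identify $S$ with the surface $S_g$ constructed above so that $G_g<\I(V)$ and
\[ x=\sum_{i=1}^g w_i[a_i],\qquad 0<w_1<\dots<w_g,\qquad w_g>n. \]
\end{lemma}

\begin{proof}
Write $V$ as the direct sum of its radical and a symplectic subspace $V_0$. Extend the radical to a Lagrangian subspace $U$ of $V_0^\perp$. Then $U$ is isotropic of dimension $g-k$, and $V\subseteq U^\perp$. Choose a nonzero integral $x\in V$, with $x\notin U$ if $k>0$.

The subspace $U+\Q x$ is isotropic, so it lies in a Lagrangian subspace $L$ of $H_1(S,\Q)$. Choose a basis $e_1,\dots,e_g$ of $L\cap H_1(S,\Z)$ whose last $g-k$ elements span $U$, and write $x=\sum w_ie_i$. By the choice of $x$, we may assume $w_1>0$. Replacing $e_1$ by $e_1-\sum_{i>1}m_ie_i$ preserves the condition on the basis, and it replaces $w_i$ by $w_i+m_iw_1$ for $i>1$. So we can arrange the stated inequalities.

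The $e_i$ extend to a symplectic basis of $H_1(S,\Z)$, and $\Mod(S)\to\Sp(2g,\Z)$ is surjective. We may therefore choose the identification so that $[a_i]=e_i$. Then $G_g$ fixes $U^\perp\supseteq V$ by Lemma~\ref{lem:mess}.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{main:dim}]
By Harer's theorem we may assume $V\neq 0$, and by Lemma~\ref{lem:basis} we may assume $G_g<\I(V)$. By Lemma~\ref{lem:mess} and transfer, the group $G_g\cap\Mod(S)[3]$ has nonzero rational homology in degree $d$. Hence $\vcd(\I(V))\geq d$.
\end{proof}

\section{Infinite generation of homology}\label{sec:top}

In this section we prove Theorem~\ref{main:top}. We first find a subcomplex of $\B$ that carries the fundamental class of $G=G_g$. We then show that this class is detected in one layer of the filtration. Fix $x$ and an identification of $S$ with $S_g$ as in Lemma~\ref{lem:basis}.

\subsection{A subcomplex for the Mess subgroup}

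Let $x_j=\sum_{i\leq j}w_i[a_i]\in H_1(S_j,\Z)$. We define collections $\Y_j$ of oriented multicurves in $S_j$. The only member of $\Y_2$ is $a_1\cup a_2$. For $j\geq 3$, regard the disk removed from $S_{j-1}$ as a marked point $z$. A member of $\Y_j$ is the union of $a_j$ with a placement of some member $\bar M$ of $\Y_{j-1}$. Both copies of a doubled curve inherit its orientation.

In passing from $\bar M$ to $M\in\Y_j$, the dual graph changes by attaching a loop, either at a vertex or at the midpoint of an edge. So the dual graph of $M$ is a union of $j$ directed circles, and the edges of the $i$th circle are the curves in the class $[a_i]$. Each vertex lies on at least two circles, and two circles share at most one vertex. We record two consequences.

First, $M$ is a cell of $\B_{x_j}(S_j)$. Its polytope is the product of simplices on which the weights along the $i$th circle add up to $w_i$. Each region has as many incoming as outgoing boundary components, so $M$ is funnel-free.

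Second, if a mapping class fixes $x_j$ and takes one member of $\Y_j$ to another, then it permutes the classes $[a_i]$. It fixes each of them because the $w_i$ are distinct. So it induces an isomorphism of dual graphs that preserves the numbering of the circles. There is at most one such isomorphism, since a vertex is determined by the circles through it, and an edge by its circle and its initial vertex. In particular, a mapping class that fixes $x_j$ and preserves $M$ fixes each curve of $M$.

\begin{lemma}\label{lem:acyclic}
The cells in $\Y_j$ form an acyclic $G_j$-invariant subcomplex of $\B_{x_j}(S_j)$ of dimension $j-2$.
\end{lemma}

\begin{proof}
We use induction, starting from the point $\Y_2$. A face of $M\in\Y_j$ is obtained by deleting curves while keeping at least one in each class. The result is the union of $a_j$ with a placement of a face of $\bar M$, so $\Y_j$ is a subcomplex. Invariance follows from the definition of $G_j$. A vertex placement gives a cell of dimension $\dim P_{\bar M}$, and an edge placement gives a cell of one dimension more.

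Forgetting the last handle, and adding the weights on the two copies of a doubled curve, defines a cellular map $\Y_j\to\Y_{j-1}$. Filter $\Y_j$ by the preimages of the skeleta. The cells over $\bar M$ contribute the chain complex of the tree $\T(\bar M)$, shifted by $\dim P_{\bar M}$. So the map induces an isomorphism on the homology of each filtration quotient, and hence on homology.
\end{proof}

Write $\Y=\Y_g$, and call its cells of dimension $g-2$ \emph{top cells}. They are obtained by using an edge placement at every stage. Set
\[ m=d-(g-2)=3g-3-k. \]

\begin{lemma}\label{lem:topcells}
The action of $G$ on $\Y$ has the following properties.
\begin{enumerate}
\item For every cell $M$, we have $\cd(G_M)\leq m$.
\item If $M$ is a top cell, then each of its $g-1$ regions $R$ is a four-holed sphere containing an essential curve $\delta_R$ that separates $S$, and
\[ G_M=\Theta\times\prod_R\langle T_{\delta_R}\rangle\cong\Z^m. \]
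Here $\Theta<\Z^M$ consists of the multitwists whose exponents add up to zero along the $i$th circle for each $i\leq k$.
\item Two top cells in the same $\I(V)$-orbit are in the same $G$-orbit.
\end{enumerate}
\end{lemma}

\begin{proof}
We follow the stages of the construction. Let $M\in\Y_j$ lie over $\bar M\in\Y_{j-1}$. By \eqref{eq:mess} and Lemma~\ref{lem:tree}, the kernel of $(G_j)_M\to(G_{j-1})_{\bar M}$ has the central subgroup $\langle T_{\delta_j}\rangle\times A_j$, and the quotient is the stabilizer in $\pi_1(S_{j-1})$ of a vertex or edge of $\T(\bar M)$. These stabilizers are free. Adding dimensions over all stages gives $\cd(G_M)\leq 1+2(g-2)+(g-k)=m$, which is (1).

The description in (2) holds for $G_2$ by definition. Suppose that $M$ is obtained by doubling a curve of $\bar M$ into $c$ and $c'$. The new region is a four-holed sphere containing $\delta_j$. The edge stabilizer is generated by pushing $z$ around the annulus, so the kernel above is
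\[ \langle T_cT_{c'}^{-1}\rangle\times\langle T_{\delta_j}\rangle\times A_j. \]
The old curves $\delta_R$ miss the annulus and remain separating in $S_j$. Each multitwist in $(G_{j-1})_{\bar M}$ lifts to the corresponding multitwist in $S_j$, using $c$ for the doubled curve, and this lift lies in $(G_j)_M$. This proves (2).

For (3), the two cells have isomorphic dual graphs with numbered circles. We show by induction that top cells $M,M'$ of $\Y_j$ with this property differ by an element of $G_j$. Deleting the $j$th circle and erasing its vertex gives an isomorphism between the graphs of $\bar M$ and $\bar M'$ that matches the curves being doubled. By induction and \eqref{eq:mess}, we may assume $\bar M=\bar M'$. The isomorphism is then the identity, so $M$ and $M'$ are edges of $\T(\bar M)$ over the same curve. The group $\pi_1(S_{j-1})$ acts transitively on these edges.
\end{proof}

\subsection{Detecting the fundamental class}

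For the rest of the paper, homology is rational. For a complex $C$ of $K$-modules, $H_*(K,C)$ denotes the homology of $K$ with coefficients in $C\otimes\Q$. When $C$ is the chain complex of a pair, this is the equivariant homology $H_*^K$ of the pair; see \cite[Chapter VII]{brown}. We abbreviate $\I(V)$ to $\I$.

\begin{lemma}\label{lem:detect}
Let $M$ be a top cell of $\Y$. The inclusions $G_M\to\I_M$ and $\Z=C_0(M)\to C(M)$ induce an injection
\[ H_m(G_M)\to H_m(\I_M,C(M)). \]
\end{lemma}

\begin{proof}
Each region $R$ is a sphere with two incoming and two outgoing punctures. We use standard facts about this surface \cite[Sections 2.2.5 and 4.2.4]{fm}. The group $\PMod(R)$ is free of rank two. It has three orbits of essential curves, one for each way of dividing the punctures into pairs. Twists about curves in two different orbits form a basis of its abelianization. The stabilizer of a curve is generated by the twist about it, and distinct curves intersect.

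The admissible curves form one of the three orbits. They are homologically nontrivial in $S$, so $\delta_R$ lies in a different orbit. Hence there is a homomorphism $u_R$ from $\PMod(R)$ to an infinite cyclic group $\langle t\rangle$ that kills the twists about admissible curves and sends $T_{\delta_R}$ to $t$.

Let $C'$ be the complex $\Z[t^{\pm1}]\to\Z$, in degrees $1$ and $0$, given by the augmentation. Fix an admissible curve $c$ in $R$. The rule $f(c)\mapsto u_R(f)$ is well defined, and it gives a $u_R$-equivariant chain map $C(R)\to C'$ that is the identity in degree zero. The homology $H_*(\langle t\rangle,C')$ is the homology of a circle relative to a point. It is concentrated in degree $1$, and $H_1(\langle t\rangle)$ maps isomorphically onto it.

The group $\I_M$ lies in the group $\Pi$ of all mapping classes that fix each oriented curve of $M$. This is a central extension of $\prod\PMod(R)$ with kernel $\Z^M$. Lifting a free basis of each $\PMod(R)$ to mapping classes supported in $R$ shows that
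\[ \Pi\cong\Z^M\times\prod_R\PMod(R). \]
Since $\Theta$ is a direct summand of $\Z^M$, there is a retraction $\Pi\to\Theta$. Together with the $u_R$, it gives a homomorphism
\[ \Psi:\Pi\to\Theta\times\langle t\rangle^{g-1}. \]
By Lemma~\ref{lem:topcells}(2), the restriction of $\Psi$ to $G_M$ is an isomorphism. We also have a $\Psi$-equivariant chain map $C(M)\to(C')^{\otimes(g-1)}$. By the K\"unneth formula, the composition
\[ H_m(G_M)\to H_m(\I_M,C(M))\to H_m\bigl(\Theta\times\langle t\rangle^{g-1},(C')^{\otimes(g-1)}\bigr) \]
is an isomorphism. So the first map is injective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:top}]
By \eqref{eq:layers} and transfer, $H_{d+1}^{\I}(\B_n,\B_{n-1})=0$ for all $n$. The groups $H_d^{\I}(\B_n)$ therefore form an increasing sequence of subspaces of $H_d^{\I}(\B)=H_d(\I)$. This sequence depends only on $V$ and $x$. We will show that infinitely many of its inclusions are proper.

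Let $G$ and $\Y$ be as above, and set $\Y(n)=\Y\cap\B_n$. By Lemmas~\ref{lem:mess} and~\ref{lem:acyclic}, we have $H_d^G(\Y)\cong\Q$. Choose the least $n$ such that some $\zeta\in H_d^G(\Y(n))$ maps to a generator. Then $\zeta$ has nonzero image in $H_d^G(\Y(n),\Y(n-1))$. In particular, $\Y$ has a cell of height $n$. Every point of $\Y$ has total weight $\sum w_i$, so $n\geq w_g$.

The cells of $\Y$ are funnel-free. So, under the isomorphism of Proposition~\ref{prop:filtration}, the chain complex of $(\Y(n),\Y(n-1))$ is the sum of the $O_M\otimes C_0(M)$ over the cells $M$ of $\Y$ with height $n$. The stabilizer $\I_M$ of such a cell acts trivially on $O_M$. By Shapiro's lemma,
\[ H_d^G(\Y(n),\Y(n-1))=\bigoplus_M H_{d-\dim P_M}(G_M), \]
with one summand for each $G$-orbit of these cells. By Lemma~\ref{lem:topcells}(1), only top cells contribute.

Similarly, $H_d^{\I}(\B_n,\B_{n-1})$ has one summand for each $\I$-orbit of funnel-free cells of height $n$. For a top cell $M$ of $\Y$, this summand is $H_m(\I_M,C(M))$. By Lemma~\ref{lem:topcells}(3), different $G$-orbits of top cells give different summands. So Lemma~\ref{lem:detect} shows that
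\[ H_d^G(\Y(n),\Y(n-1))\to H_d^{\I}(\B_n,\B_{n-1}) \]
is injective. It follows that the image of $\zeta$ in $H_d^{\I}(\B_n)$ does not lie in $H_d^{\I}(\B_{n-1})$.

By Lemma~\ref{lem:basis}, we can make $w_g$, and hence $n$, arbitrarily large while keeping $x$ fixed. Thus $H_d(\I)$ is infinite dimensional. By transfer, the rational homology of a finite index subgroup surjects onto that of $\I$, and this completes the proof.
\end{proof}

\end{document}
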